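# Nonobtuse triangulations of polyhedral surfaces: the worst-case exponent is 7/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polyhedral surface made of $n$ triangles in $\mathbb R^d$ has a refinement into $O(n^{7/3}\log^2 n)$ right triangles. The constant is absolute, and there is no restriction on the topology or on the shapes of the triangles. We also construct a polyhedron in $\mathbb R^3$ with at most $n$ faces whose boundary needs $\Omega(n^{7/3})$ triangles in any nonobtuse or acute triangulation. The worst-case size of a nonobtuse triangulation of a surface is therefore determined up to a factor $\log^2 n$.

## 1 Introduction

We study the following meshing problem. A *triangulated surface* $S$ is a collection of $n$ nondegenerate triangles in $\mathbb R^d$. Two of them meet in a common edge, in a common vertex, or not at all, and each edge lies in at most two of them. A *nonobtuse refinement* of $S$ is a triangulation of each triangle, matching along the edges, with all angles at most $\pi/2$. How many triangles does such a refinement need?

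The angle condition matters in computation. It gives the linear finite element Laplacian nonpositive off-diagonal entries, and hence a discrete maximum principle [4, 6]. It is also the natural hypothesis for fast marching on surfaces [7]. The difficulty is that a point inserted on one edge forces points on the neighbouring edges, and this propagation can circle the surface arbitrarily often.

Burago and Zalgaller [5] proved in 1960 that every polyhedral surface has an acute triangulation, without bounding its size. Saraf [9] gave another proof, and Maehara [8] gave a bound that depends on the lengths and angles of $S$. Bounds in terms of $n$ alone are known in the plane. Bern, Mitchell and Ruppert [2] obtained a linear bound for polygons. Bishop [3] obtained $O(n^{5/2})$ for planar straight line graphs, where the classical lower bound is quadratic [1]. We know of no published bound in terms of $n$ alone for general surfaces, and of no published superquadratic lower bound.

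In this article we show that the worst-case size for surfaces lies between
$$
c\,n^{7/3}\qquad\text{and}\qquad C\,n^{7/3}\log^2 n .
$$
The upper bound also applies in the plane, where it improves the exponent in [3]. Our example for the lower bound is not planar, and we make no claim about the optimal planar exponent.

We use Bishop's framework [3]: reduce to Gabriel edges, propagate points along paths, isolate the regions where paths return, and bend the paths there so that they terminate. To see what this costs, consider a path that returns to its first edge displaced by $p$. Let $t^2$ be the sum of the squares of its step lengths, and suppose $|p|\le t$. The path can be bent into a closed one if neighbouring paths are present at spacing about $t^2/|p|$. Section 4 shows that such a spacing can also be forced. The size of the mesh is thus governed by the integral of $|p|/t^2$ over all returning paths.

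The new part of the argument is a sharp estimate of this integral that does not use planarity. The displacement $p$ depends only on the lines that carry the edges crossed, and it vanishes if these lines are concurrent. We charge the failure of concurrency either to single corners of $S$ or to triples of edges. Balancing the two charges gives the exponent $7/3$.

Section 2 recalls the reduction to Gabriel sets and constructs the return bands. Section 3 proves the upper bound, and Section 4 gives the example. The geometric estimate used in Section 3 is proved in the Appendix, Section 5. Throughout, $f\lesssim g$ means $f\le Cg$ with an absolute constant $C$.

## 2 Gabriel sets and propagation

Let $V$ be a finite set of points on the edges of $S$ that contains all vertices. In each triangle $F$, every segment between consecutive points of $V$ on a side is the diameter of an open disk in the plane of $F$. We call $V$ a *Gabriel set* if, for every $F$, these disks contain no point of $V\cap\partial F$. We use the following result, which is derived from [2] in [3, Theorem 2.1].

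**Theorem 2.1 (Bern–Mitchell–Ruppert).** *Suppose that the disks of $F$ contain no point of $V\cap\partial F$, and that no interior point of $F$ lies in more than two of them. Then $F$ has a triangulation by $O(|V\cap\partial F|)$ right triangles whose boundary vertices are exactly the points of $V\cap\partial F$ and the centres of the disks.*

The incircle of $F$ touches the sides at three *cusps*. At a corner $v$, the two segments from $v$ to the adjacent cusps are exchanged by reflection in the angle bisector. If $z$ lies on one of them and $z'$ is its mirror image, we call $z\to z'$ a *step*. Its length is
$$
\ell=\theta|z-v|,\qquad \theta=2\sin(\varphi/2),
$$
where $\varphi$ is the angle at $v$.

Assume that $V$ contains all cusps. We say that $z\in V\cap\partial F$ is *covered in $F$* if it is a vertex or cusp of $F$, or if $z'\in V$, or if
$$
\delta g\le \ell^2/2\qquad\text{or}\qquad \delta\le\theta\ell/2 . \tag{2.1}
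$$
Here $g$ is the length of the gap of $V$ that contains $z'$, and $\delta$ is the distance from $z'$ to the nearer end of that gap. A covered point stays covered when $V$ is enlarged.

**Lemma 2.2.** *If every point of $V$ is covered in every triangle containing it, then $S$ has a refinement into $O(n+|V|)$ right triangles.*

*Proof.* Consider a gap of $V$ whose ends are at distances $a<b$ from the corner $v$ to which it belongs. Its disk lies in the open disk about $v$ through the two adjacent cusps. The three corner disks are disjoint, and each meets $\partial F$ only in its own two segments. Hence no point lies in three of the disks on gaps.

A point on the other segment, at distance $x$ from $v$, lies in the disk on our gap exactly when
$$
(x-a)(b-x)>(a+b)x\theta^2/2 .
$$
This requires $a<x<b$. Since $x$, $x-a$ and $b-x$ are then at most $a+b$, either inequality in (2.1) excludes it. Now apply Theorem 2.1 to each triangle. The triangulations match along the edges. ∎

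Fix $N=\max(6n,N_0)$, where $N_0$ is a large absolute constant. A *state* is a triple $(e,F,u)$, where $e$ is a side of $F$ and $u$ is a unit vector along $e$. There are at most $N$ states. Each state carries its own copy of $e$, taken as an interval closed on the left and open on the right, oriented by $u$. The cusp splits this copy into two half-open intervals, which we call *sectors*.

The step sends a sector to another side $e'$ of $F$ and reflects $u$ to $u'$. If $e'$ lies in a second triangle $F'$, we regard the image as lying in the state $(e',F',u')$. This defines an injective partial map $\phi$, which is a translation on each sector where it is defined.

A *loop* is an orbit segment $x,\phi x,\dots,\phi^kx$ in which the first $k$ states are distinct and the last state equals the first. Thus $k\le N$. A *band* consists of the loops that start in a half-open interval $J$ and pass through one fixed sequence of sectors. When we compare bands, we omit the last point of each loop. The next lemma is an analogue of Bishop's construction of return regions.

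**Lemma 2.3.** *There are at most $4N$ pairwise disjoint bands such that every orbit segment of $4N$ steps contains a loop of one of them.*

*Proof.* Let $\xi$ be the left endpoint of a sector. Choose one loop within the $N$ steps after $\xi$ and one within the $N$ steps before $\xi$, whenever these steps exist. Extend each chosen loop to a band with maximal $J$. This gives at most $4N$ bands.

Given an orbit segment of $2N$ steps, slide it to the left, keeping its sequence of sectors, until it contains some $\xi$. It then contains the $N$ steps before or after $\xi$. So the original segment contains a loop of one of our bands.

Now repeatedly select the widest unselected band, and delete from the other unselected bands every loop that meets it. For each state shared with the selected band, this removes from $J$ a half-open interval at least as long as $J$. What remains of $J$ is therefore still an interval, possibly empty. The selected bands are disjoint.

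Every deleted loop meets a selected loop, and that loop lies on the same orbit within $N$ further steps on either side. Apply this to the middle $2N$ steps of a segment of $4N$ steps. ∎

## 3 Refinement of an arbitrary surface

**Theorem 3.1.** *Every triangulated surface with $n\ge2$ triangles in $\mathbb R^d$ has a refinement into $O(n^{7/3}\log^2n)$ right triangles, with an absolute constant.*

We first show how to terminate a path inside one band. We then estimate the total cost over all bands.

### 3.1 Terminating a path in a band

Fix a band and let $y\in\overline J$ denote arclength. Write $z_0(y),\dots,z_k(y)$ for the points of its loops and $u_0,\dots,u_k=u_0$ for the directions. Let $L_i$ be the oriented line that carries $z_i$, and let $v_i$ be the corner of step $i$. Then
$$
z_{i+1}-z_i=x_i(y)(u_{i+1}-u_i),\qquad z_k(y)=z_0(y)+pu_0 . \tag{3.1}
$$
Here $x_i$ is affine with slope one, does not change sign on $J$, and satisfies $|x_i|=|z_i-v_i|$. The constant $p$ is the *pitch*. Put
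$$
\theta_i=|u_{i+1}-u_i|,\qquad \ell_i=\theta_i|x_i|,\qquad A=\sum\theta_i^2\le4k .
$$
For suitable $y_*\in\mathbb R$ and $\beta\ge0$,
$$
\sum\ell_i(y)^2=A\big(\beta^2+(y-y_*)^2\big),\qquad \sum\theta_i\ell_i(y)\ge A|y-y_*| . \tag{3.2}
$$

The identity $pu_0=\sum x_i(y)(u_{i+1}-u_i)$ holds for all real $y$. At $y=y_*$ it gives $|p|\le\sqrt{kA}\,\beta$. The $i$th term is orthogonal to $u_i+u_{i+1}$, and $|u_0-\frac12(u_i+u_{i+1})|\le\sqrt{kA}$. Taking the scalar product with $u_0$ therefore gains a factor $\sqrt{kA}$. Thus
$$
|p|\le2k\beta,\qquad |p|\le kA\beta . \tag{3.3}
$$

We cut $\overline J$ into closed intervals called *pieces*. The part where $|y-y_*|\ge4k\beta$ forms at most two *outer* pieces. The rest is cut into $O(\log N)$ *inner* pieces $I$ whose width $W$ satisfies
$$
W\le\tfrac14\max\big(\beta,\operatorname{dist}(I,y_*)\big).
$$
For an inner piece put $\mu_i=\min_I\ell_i$ and $t=(\sum\mu_i^2)^{1/2}$. Since $\ell_i$ is $\theta_i$-Lipschitz, (3.2) gives
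$$
\sum\ell_i(y)^2\le2t^2\quad(y\in I),\qquad \sum\theta_i^2\le t^2/W^2 . \tag{3.4}
$$

Each piece receives a finite *background* $B\subset I$ that contains its endpoints. For an outer piece, $B$ contains nothing else. For an inner piece, $B$ is evenly spaced, with as few points as possible subject to having gaps at most
$$
g=\max\Big(\frac t2,\ \frac{t^2}{2|p|}\Big),
$$
where $g=\infty$ if $p=0$. Then
$$
|B|\lesssim1+c,\qquad c:=\min\Big(\frac Wt,\ \frac{W|p|}{t^2}\Big). \tag{3.5}
$$

**Lemma 3.2.** *Suppose that $V$ contains the vertices, the cusps, and the points $z_i(y')$ for $y'\in B$, $0\le i\le k$. For every $y\in I$ there are $y_0=y,y_1,\dots,y_k\in I$, with $y_k=y-p$ or $y_k\in B$, that have the following property. Once the points $z_i(y_i)$ are added to $V$, both $z_i(y_i)$ and $z_{i+1}(y_{i+1})$ are covered in the triangle of step $i$. The same holds for the band traversed backwards, with pitch $-p$.*

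*Proof.* Move monotonically from $y$ towards $y-p$, and stay fixed after reaching $y-p$ or a point of $B$.

In an inner piece the required distance is at most $\min(|p|,g)$. By the first inequality in (2.1), step $i$ may move by $\mu_i^2/(2g)$. These allowances add up to $t^2/(2g)\ge\min(|p|,g)$.

In an outer piece the required distance is at most $|p|$. By the second inequality in (2.1), step $i$ may move by $\frac12\theta_i(\ell_i(y)-\theta_i|p|)_+$. By (3.2) and (3.3), these allowances add up to at least
$$
\tfrac12A(|y-y_*|-|p|)\ge kA\beta\ge|p| .
$$
The backward case is symmetric. ∎

If $y_k=y-p$, the bent path is closed. Otherwise it has merged into a background loop.

### 3.2 The total cost

We bound the numbers $c$ by two quantities, each of which has a small sum over all inner pieces.

**The charge to corners.** Consider a sector with corner $v$, direction $u$ and parameter $\theta$. Let $P$ be the orthogonal projection onto $u^\perp$, and define the norm
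$$
\|w\|=|w|+|Pw|/\theta .
$$
Let $\#(r)$ be the number of vertices $q$ of $S$ with $\|q-v\|\le r$. Put $K=N^4$. The sector is *stable at scale $r$* if
$$
\#(Kr)<2\,\#(r/K).
$$
Since $1\le\#(r)\le N$, any family of unstable scales with mutual ratios at least $K^2$ has at most $\log_2N$ members. So each sector is unstable at only $O(\log^2N)$ powers of two.

In an inner piece, let $r_i$ be the power of two with $r_i\le\max_I|x_i|<2r_i$. We call step $i$

- *tiny* if $\theta_i\le t/(NW)$;
- *central* if it is not tiny and its sector is stable at $r_i$;
- *active* otherwise.

Define
$$
\Theta=\frac Wt\sum_{i\ \rm active}\theta_i .
$$
By (3.4), $\theta_iW/t\le2W/r_i$. The pieces that cross a given sector with a given value $r_i=r$ have total width at most $2r$, because the bands are disjoint. There are at most $2N$ sectors and $O(N\log N)$ pieces. Hence
$$
\sum_{\rm inner\ pieces}(1+\Theta)\lesssim N\log^2N . \tag{3.6}
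$$

**The charge to triples.** Let a point move at unit speed along an oriented line. Let $Z$ and $Z'$ be the vectors from it to its nearest points on two given lines. They are affine functions of the arclength. The unit vector in the direction of $(Z,Z')\in\mathbb R^{2d}$ has speed
$$
\omega=\min_{w\in\mathbb R}\frac{|(\dot Z,\dot Z')-w(Z,Z')|}{|(Z,Z')|}, \tag{3.7}
$$
where we set $\omega=0$ if the denominator vanishes. The radial projection of a straight line onto the sphere has length at most $\pi$, so $\int\omega\le\pi$.

For an inner piece and $0\le j<k$, let $\Omega_j(y)$ be the sum of $\omega$ for the moving point $z_j(y)$ over all pairs of lines $L_i,L_{i'}$ with $0\le i,i'<k$. There are at most $N^3$ triples of states, and the bands are disjoint. Hence
$$
\sum_{\rm inner\ pieces}\ \sum_{j=0}^{k-1}\int_I\Omega_j(y)\,dy\le\pi N^3 . \tag{3.8}
$$

The following estimate is proved in the Appendix.

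**Proposition 3.3.** *Let $\nu=N^{1/3}$. For every inner piece, every $0\le j<k$ and every $y\in I$,*
$$
\frac{\min(|p|,W)}t\lesssim\nu(1+\Theta),\qquad c\lesssim\nu(1+\Theta)+\frac{W\,\Omega_j(y)}{\nu^2}.
$$

**Algorithm 3.1 (construction of $V$).**

1. Insert all vertices, all cusps, and all background loops $z_0(y),\dots,z_k(y)$, $y\in B$. The only points that may be uncovered are the cusps and the two ends of each background loop.
2. If $y\in B$ and $y+p\in I$, continue the end $z_k(y)=z_0(y+p)$ by Lemma 3.2. If $y\in B$ and $y-p\in I$, continue the end $z_0(y)=z_k(y-p)$ backwards in the same way.
3. Call the remaining ends and the cusps *loose*. From each loose point, follow $\phi$ into the adjacent triangle in which it is not yet covered, if there is one, and insert the points visited. Stop on reaching the boundary of $S$ or the start of a loop of a band. In the second case finish with Lemma 3.2.

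*Proof of Theorem 3.1.* By Lemma 2.3, each path in step 3 has $O(N)$ points. Every bent path is closed or terminates at an end of a background loop, and every such end is treated in step 2 or 3. So all points of $V$ are covered.

A loose end of an inner piece comes from a point of $B$ within distance $|p|$ of an endpoint of $I$. Since $g\ge t/2$, there are $O(1+\min(|p|,W)/t)$ of them. An outer piece has at most four loose ends. Together with (3.5), this gives
$$
|V|\lesssim N^2+\sum_{\rm inner\ pieces}\Big(kc+N+N\,\frac{\min(|p|,W)}t\Big).
$$
For each inner piece choose $j$ and $y$ such that $kW\Omega_j(y)\le\sum_{j'}\int_I\Omega_{j'}$. Proposition 3.3, (3.6) and (3.8) give
$$
|V|\lesssim N\nu\cdot N\log^2N+N^3/\nu^2\lesssim N^{7/3}\log^2N .
$$
Lemma 2.2 completes the proof. ∎

## 4 An extremal example

**Theorem 4.1.** *For every sufficiently large $n$ there is a polyhedron in $\mathbb R^3$, bounded by an embedded closed surface with at most $n$ triangular faces, such that every triangulation of its boundary by flat nonobtuse triangles has $\Omega(n^{7/3})$ triangles.*

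As in the quadratic example of [1], many long parallel edges are made to receive the same forced points. Here the points are forced by tunnels with nonzero pitch. Each tunnel costs only $O(1)$ new faces, because its ceiling and floor are shared with many other tunnels.

### 4.1 A necessary condition

For a point $z$ on an edge, let $\rho(z)$ be its distance to the nearest point of $V$ on that edge. The Gabriel property is equivalent to
$$
\rho(z)\le|z-v|\qquad\text{whenever } z\in\partial F,\ v\in V\cap\partial F . \tag{4.1}
$$

The vertices of a nonobtuse refinement that lie on the edges of $S$ form a Gabriel set. Indeed, the triangulation of $F$ is locally Delaunay, so its circumdisks contain no vertices. Each boundary edge is opposite a nonobtuse angle, so the inner half of its diametral disk lies in such a circumdisk.

**Lemma 4.2.** *Let $V$ be a Gabriel set, and let $Q$ be a convex planar polygon that is a union of triangles of $S$. Suppose that $z\in\partial Q$, and that its orthogonal projection $z'$ onto the line of a side of $Q$ lies on that side. Then*
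$$
\rho(z)^2\le\rho(z')^2+|z-z'|^2 .
$$

*Proof.* By (4.1), $\rho$ is $1$-Lipschitz on the boundary of each triangle. Let $v$ be the point of $V$ nearest to $z'$ on that side. Cut the segment $zv$ where it crosses edges. This gives $\rho(z)\le|z-v|$, and Pythagoras' theorem gives the claim. ∎

### 4.2 The polyhedron

Let $m$ be large, and use coordinates $(s,y,\zeta)$. Put
$$
\varepsilon=m^{-3},\qquad\lambda_j=4^j,\qquad Y=m^2\lambda_m,\qquad Y_i=2iY,\qquad H=[0,(2m+2)Y].
$$
For integers $1\le i,j\le m$ and $m/2\le w<m$, define
$$
R_{ij}=Y_i+\big[\tfrac13m^2\lambda_j,\ m^2\lambda_j\big],\qquad I_{ijw}=Y_i+\big[(w-1)m\lambda_j,\ (w-\tfrac12)m\lambda_j\big].
$$
The intervals $R_{ij}$ are pairwise disjoint. So are the *windows* $I_{ijw}\subset R_{ij}$. The solid is the union of the following boxes.

| Box | $s$ | $y$ | $\zeta$ |
|---|---|---|---|
| roof | $[-1,\,2m\lambda_m]$ | $H$ | $[0,1]$ |
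| floor $j$ | $[-(j+\frac32)\varepsilon,\,m\lambda_j]$ | $H$ | $[-(j+\frac12)\varepsilon,\,-j\varepsilon]$ |
| left wall $(i,j)$ | $[-(j+\frac54)\varepsilon,\,-(j+1)\varepsilon]$ | $R_{ij}$ | $[-j\varepsilon,0]$ |
| right wall $(i,j,w)$ | $[w\lambda_j,\,w\lambda_j+\varepsilon]$ | $I_{ijw}$ | $[-j\varepsilon,0]$ |

The walls are pairwise disjoint. A wall with index $j$ joins the interior of the underside of the roof to the interior of the top of floor $j$. It passes outside all floors with smaller index. The boundary of the solid is therefore an embedded closed surface.

On the underside of the roof we draw:

- the *long lines* $s=-r\varepsilon/m^3$, $y\in H$, for $0\le r\le m^3$;
- for each $i$, a fan of segments $s=r(y-Y_i)/m^3$, $0\le y-Y_i\le Y$, for $0\le r\le m^2$, together with the segment joining their far ends;
- for each left wall, the rectangle between it and the line $s=-\varepsilon$;
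- for each right wall, the trapezoid over $I_{ijw}$ between it and the outer segment $s=(y-Y_i)/m$ of the fan.

The trapezoid has width between $\lambda_j/2$ and $\lambda_j$.

On top of floor $j$ we draw the lines $s=-(j+1)\varepsilon$ and $s=r\lambda_j/m$ for $1\le r<m^2$. We also extend the two short sides of the foot of each right wall to the next of these lines.

The boxes and drawings have $O(m^3)$ vertices in total. Triangulate every face, using just these vertices and respecting the drawn segments. We obtain a surface $S_m$ with $O(m^3)$ triangles.

### 4.3 Proof of Theorem 4.1

Let $V$ be a Gabriel set of $S_m$. Fix a long line and a window $I_{ijw}$, and write $\lambda=\lambda_j$. Take a point of the line whose coordinate $y$ lies in the window, at distance at least $12\lambda$ from its ends. Put $x=y-Y_i$, so that $(m/2-1)m\lambda\le x\le m^2\lambda$.

Follow successive orthogonal projections around the tunnel. The path crosses the long lines and the fan, crosses the trapezoid, descends the right wall, crosses floor $j$, climbs the left wall, and returns along the roof to the chosen line. Every step lies in a convex polygon that is a union of triangles of $S_m$. The same is true of the path in the opposite direction.

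The fan and the floor each contribute at most $m^2$ steps of length at most $(1+o(1))\lambda/m$. The step across the trapezoid has length at most $\lambda$, and all other steps have total length $O(m\varepsilon)$. So the squared step lengths add up to at most $4\lambda^2$.

Consecutive segments of the fan make angles at most $m^{-3}$. Crossing the fan therefore multiplies the distance to its apex by $1-O(m^{-4})$. Outside the fan and the trapezoid, $y$ does not change. The two paths thus return at the following values of $y-Y_i$:
$$
\frac{x\,(1-O(m^{-4}))}{\sqrt{1+m^{-2}}}=x-\frac{x}{2m^2}+O(\lambda/m),
$$
$$
\frac{(x+w\lambda/m)(1-O(m^{-4}))}{\sqrt{1+m^{-2}}}=x+\frac{x}{2m^2}+O(\lambda/m).
$$
In the second formula we used $w\lambda=x/m+O(\lambda)$. The two displacements $p_\pm$ have opposite signs, and $\lambda/5\le|p_\pm|\le\lambda$. By Lemma 4.2, along the chosen line,
$$
\rho(y)^2\le\rho(y+p_\pm)^2+4\lambda^2 .
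$$
If $\rho(y)\ge\lambda$, choose the displacement directed towards the nearest point of $V$. Then $\rho(y)^2\le(\rho(y)-\lambda/5)^2+4\lambda^2$, and so $\rho(y)\le11\lambda$.

The window has length $m\lambda/2$. It therefore contains $\Omega(m)$ points of $V$ on each long line. There are $\Omega(m^3)$ disjoint windows and more than $m^3$ long lines. Hence every Gabriel set of $S_m$ has $\Omega(m^7)$ points.

It remains to force a triangulation of the boundary to respect the drawn edges. Condition (4.1) is preserved when the vertices of the surface converge and the sets $V$, of bounded size, converge with them. By compactness, the same lower bound holds for all sufficiently small perturbations of the vertices of $S_m$.

Choose a generic small perturbation. It is still embedded, and no two of its triangles are coplanar. Every triangulation of this surface by flat triangles is then a refinement. If it is nonobtuse, it has $\Omega(m^7)$ triangles. Take $m$ proportional to $n^{1/3}$. ∎

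**Remark 4.3.** The faces of a tetrahedron with nonobtuse dihedral angles are nonobtuse triangles (see [4]). So every nonobtuse tetrahedral mesh of this polyhedron also has $\Omega(n^{7/3})$ elements.

## 5 Appendix

We prove Proposition 3.3. The first subsection expresses the pitch in terms of the lines alone.

### 5.1 Balanced steps

Let $L,L'$ be oriented lines with directions $u,u'$ and $\theta=|u'-u|\le1$. A step from $z\in L$ to $z'\in L'$ is *balanced* if $(z'-z)\cdot(u+u')=0$. Each $z$ has exactly one balanced partner, and the correspondence is a translation in arclength. The lines need not be coplanar. The steps (3.1) are balanced.

For any point $o$, write $z-o=\tau u+H$ with $H\perp u$, and put $h=|H|=\operatorname{dist}(o,L)$. Use primes for $L'$, and let $\ell=|z'-z|$.

**Lemma 5.1.** *For a balanced step,*
$$
\tau'-\tau=q_o(L,L'):=\frac{(H+H')\cdot(u'-u)}{2-\theta^2/2},\qquad |q_o(L,L')|\le\theta(h+h'), \tag{5.1}
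$$
$$
\big||z'-o|^2-|z-o|^2\big|\le2\ell(h+h'),\qquad \ell\le2\operatorname{dist}(z,L'). \tag{5.2}
$$

*Proof.* Balance gives
$$
2(\tau'-\tau)=(z+z'-2o)\cdot(u'-u)=(H+H')\cdot(u'-u)+(\tau'-\tau)\theta^2/2,
$$
which is (5.1). It also gives
$$
|z'-o|^2-|z-o|^2=(z'-z)\cdot\big(H+H'+\tfrac12(\tau'-\tau)(u'-u)\big),
$$
which proves the first part of (5.2). The second part follows from $|(z'-z)\cdot u'|\le\ell\theta/2$. ∎

Going once around a cyclic sequence of such lines by balanced steps translates the first line along itself. By (5.1), this pitch equals $\sum q_o(L_i,L_{i+1})$, for every choice of $o$.

### 5.2 Proof of Proposition 3.3

Fix $j$ and $y$, write $\Omega=\Omega_j(y)$, and rescale so that $t=1$. Put
$$
\sigma=(1+\Theta)/W .
$$
If $\sigma>1/\nu$, then $W\le\nu(1+\Theta)$ and both assertions are immediate. So assume $\sigma\le1/\nu$, which implies $W\ge\nu$.

By (3.4), every $\theta_i$ is at most $\sigma$. The sum of $\theta_i$ over the noncentral steps is also at most $\sigma$. The length $\Lambda=\sum\ell_i$ and the diameter $D$ of $\{z_0,\dots,z_k\}$ satisfy
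$$
D\le\Lambda\lesssim\nu^{3/2}.
$$

**Step 1: the lines of the central steps are almost concurrent.** Let $i,i'$ be central, and let $\|\cdot\|_i$ be the norm of the sector of step $i$. We have
$$
\frac1{NW}<\theta_i\le\frac1W,\qquad \frac W2<r_i\le2NW,\qquad |x_i|\le2NW,\qquad |u_i-u_{i'}|\le\frac{\sqrt N}W,
$$
and the same bounds for $i'$. It follows that $\|w\|_i\le2N^{3/2}\|w\|_{i'}$ for all $w$. Writing
$$
v_{i'}-v_i=x_iu_i+(z_{i'}-z_i)-x_{i'}u_{i'},
$$
we obtain $\|v_{i'}-v_i\|_i\lesssim N^{5/2}W$.

Let $U_i$ be the set of vertices within $\|\cdot\|_i$-distance $r_i/K$ of $v_i$. Since $K=N^4$, the set $U_i\cup U_{i'}$ lies within $\|\cdot\|_i$-distance $Kr_i$ of $v_i$. Stability gives $|U_i|>\frac12|U_i\cup U_{i'}|$. The same holds for $i'$, so the two sets meet. Therefore
$$
\|v_i-v_{i'}\|_i\lesssim N^{5/2}W/K .
$$
If there is a central step, fix one and let $o$ be its corner. Since $\theta_i\le1/W$, we conclude that
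$$
\operatorname{dist}(o,L_i),\ \operatorname{dist}(o,L_{i+1})\le1/N\qquad\text{for every central } i. \tag{5.3}
$$

**Step 2: a first bound for the pitch.** If there is no central step, (5.1) with centre $z_0$ gives $|p|\le2\sigma D$.

Otherwise, call a maximal cyclic run of noncentral steps an *excursion*. Let an excursion $E$ pass through $L_a,\dots,L_b$. Let $\sigma_E$ be the sum of its $\theta_i$, and let $D_E$ be the diameter of its points. Close it by a balanced step from $L_b$ to $L_a$, and let $p_E$ be the pitch of the resulting cycle.

Use (5.1) with centre $o$, together with (5.3), to compare $p$ with the $p_E$. Use it with centre $z_a$ to bound $p_E$. This gives
$$
p=\sum_Ep_E+O(\sigma),\qquad |p_E|\le4\sigma_ED_E . \tag{5.4}
$$
In all cases,
$$
|p|\lesssim\sigma(D+1)\lesssim\nu^{1/2}. \tag{5.5}
$$
This proves the first assertion of the proposition.

We next arrange that no excursion passes through the starting point. Extend the points by $z_{i+k}=z_i+pu_i$; all steps remain balanced. If there is a central step, replace the loop by $k$ consecutive steps that begin with a central step and include the point $z_j$, and relabel. The vector $(\ell_i)$ changes in Euclidean norm by at most $|p|/W\lesssim1$. Thus $\sum\ell_i^2\lesssim1$ still holds, as do (5.4), (5.5) and the bound on $\Lambda$, with the new diameters. The quantity $\Omega$ is unchanged.

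Let $C_0$ be a large absolute constant. If $D\le C_0\nu$, then (5.5) gives $c\le W|p|\lesssim\nu(1+\Theta)$. From now on assume $D>C_0\nu$.

**Step 3: a lower bound for $\Omega$.** For a point $o'\ne z_j$ on $L_j$, put
$$
X=|o'-z_j|,\qquad \alpha_i=\operatorname{dist}(o',L_i)/X,\qquad M=M(o')=\sum_{i=0}^{k-1}\alpha_i .
$$
We claim that
$$
\Omega\gtrsim D\,\inf_{o'}M(o'). \tag{5.6}
$$
Let $Z_i$ be the vector from $z_j$ to its nearest point on $L_i$, so that $|Z_i|\le D$. For $w\ne0$ and $o'=z_j-u_j/w$, we have $\alpha_i=|\dot Z_i-wZ_i|$.

Fix $i'$ with $Z_{i'}\ne0$, and let $w'$ minimize $|\dot Z_{i'}-wZ_{i'}|$. Let $w$ be the minimizer in (3.7) for the pair $(i,i')$. The numerator there is at most $2D\omega_{ii'}$, and it bounds both $|\dot Z_i-wZ_i|$ and $|w-w'||Z_{i'}|$. Hence
$$
|\dot Z_i-w'Z_i|\le4D^2\omega_{ii'}/|Z_{i'}| .
$$
Summing over $i$ and $i'$ gives $\Omega\ge(4D^2)^{-1}\big(\sum|Z_{i'}|\big)\inf M$.

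On the other hand, (5.2) with centre $z_j$ gives
$$
D^2\lesssim\sum\ell_i(|Z_i|+|Z_{i+1}|)\lesssim\Big(D\sum|Z_i|\Big)^{1/2}.
$$
Thus $\sum|Z_i|\gtrsim D^3$, and (5.6) follows.

If $\inf M\ge\nu$, then $\Omega\gtrsim\nu^2$, and $c\le W\lesssim W\Omega/\nu^2$. It therefore suffices to prove
$$
|p|\lesssim\nu\sigma+DM/\nu^2\qquad\text{whenever } M=M(o')<\nu . \tag{5.7}
$$
Indeed, taking the infimum, using (5.6) and multiplying by $W$ then gives the second assertion.

Fix such an $o'$. By (5.2), $\big||z_i-o'|^2-X^2\big|\le CXM$ for all $i$. If $X\le2CM$, this forces $D\lesssim\nu$, which our choice of $C_0$ excludes. So
$$
X/2\le|z_i-o'|\le2X\qquad\text{for all } i. \tag{5.8}
$$

**Step 4: cycles of almost parallel lines.** Consider the whole loop or one closed excursion, with points $z_a,\dots,z_b$ of diameter $D'\ge\nu$. Let $p'$ be its pitch, and put $M'=\sum_{i=a}^b\alpha_i$. Let $\ell_*$ be the length of the closing step, with $\ell_*=0$ for the whole loop. Suppose that for some $\eta>0$,
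$$
|u_i-u_a|\lesssim\eta\quad(a\le i\le b),\qquad |p'|\lesssim\eta D',\qquad \eta\Lambda\lesssim D'\nu^{-1/2}. \tag{5.9}
$$
In particular $\eta\lesssim\nu^{-1/2}$. We show that
$$
|p'|\lesssim\sqrt{\eta M'}+\eta\ell_*+M'/D' . \tag{5.10}
$$
Let $C_1$ be a large absolute constant.

Suppose first that $\alpha_i\le C_1\eta$ for $a\le i\le b$. By (5.8), $\tau=(z_a-o')\cdot u_a$ satisfies $|\tau|\gtrsim X$. Also $|p'|\lesssim\eta X$, because $D'\le4X$. Going around the cycle changes the squared distance to $o'$ by $p'(2\tau+p')$. Summing (5.2) gives
$$
|p'|\lesssim\sum_{i=a}^{b-1}\ell_i(\alpha_i+\alpha_{i+1})+\eta\ell_*\lesssim\sqrt{\eta M'}+\eta\ell_* .
$$

Suppose instead that some $\alpha_i>C_1\eta$. Let $w_i$ be the projection of $z_i-o'$ onto $u_a^\perp$. By (5.8) and (5.9),
$$
\big||w_i|-\alpha_iX\big|\lesssim\eta X .
$$
Step $i$ is balanced, so its component along $u_a$ is $O(\eta\ell_i)$. By the last condition in (5.9), the points $w_i$ have diameter at least $D'/2$. Thus $\max|w_i|\ge D'/4$, and some $w_i$ lies at distance at least $D'/4$ from a point where the maximum is attained.

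Walk along the path from that maximum point until leaving the ball of radius $D'/8$ about it. Since $\sum\ell_i^2\lesssim1$, this takes $\gtrsim D'^2$ steps. At all points inside the ball, $|w_i|$ is at least half its maximum, so $\alpha_i\ge\eta$ if $C_1$ is large. Hence $M'\gtrsim\eta D'^2$, and $|p'|\lesssim\eta D'\lesssim M'/D'$. This proves (5.10).

**Step 5: proof of (5.7).** If there is a central step, put $R=|z_0-o|$. We distinguish two cases.

*Case 1: there is no central step, or $\sigma R\ge\nu$.* We claim that all directions differ by $O(\eta)$, where $\eta=\sigma D/\nu\ge\sigma$. This is clear if no step is central.

Otherwise $R\ge\nu^2$, which is much larger than $D$. By (5.3), each line of a central step has direction within $O(D/R)$ of $\pm(z_0-o)/R$. One step or one excursion changes the direction by at most $\sigma$, so the sign is always the same. All directions therefore differ by $O(\sigma+D/R)=O(\eta)$.

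The other conditions in (5.9) follow from (5.5) and $\sigma\le1/\nu$. Applying (5.10) to the whole loop, and using $D\ge\nu$, we get
$$
|p|\lesssim\sqrt{\sigma DM/\nu}+M/D\lesssim\nu\sigma+DM/\nu^2 .
$$

*Case 2: $\sigma R<\nu$.* If an excursion has $D_E<\nu$, then $|p_E|\le4\nu\sigma_E$ by (5.4). Every other excursion satisfies (5.9) with $\eta=\sigma_E$. Both $L_a$ and $L_b$ pass within $1/N$ of $o$, so (5.2) gives
$$
\ell_*\le2\operatorname{dist}(z_b,L_a)\lesssim1+\sigma_E(R+D)\lesssim\nu .
$$
Write $M_E=\sum_{i=a}^b\alpha_i$. By (5.10),
$$
|p_E|\lesssim\sqrt{\sigma_EM_E}+\nu\sigma_E+M_E/\nu\lesssim\nu\sigma_E+M_E/\nu .
$$
Now $\sum\sigma_E\le\sigma$ and $\sum M_E\le2M$. Summing in (5.4) gives
$$
|p|\lesssim\nu\sigma+M/\nu\le\nu\sigma+DM/\nu^2 .
$$

This proves (5.7), and with it Proposition 3.3. ∎

## References

[1] M. Bern and D. Eppstein, Polynomial-size nonobtuse triangulation of polygons, *Internat. J. Comput. Geom. Appl.* 2 (1992), 241–255.

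[2] M. Bern, S. Mitchell and J. Ruppert, Linear-size nonobtuse triangulation of polygons, *Discrete Comput. Geom.* 14 (1995), 411–428.

[3] C. J. Bishop, Nonobtuse triangulations of PSLGs, *Discrete Comput. Geom.* 56 (2016), 43–92; arXiv:2007.10041.

[4] J. Brandts, S. Korotov, M. Křížek and J. Šolc, On nonobtuse simplicial partitions, *SIAM Rev.* 51 (2009), 317–335.

[5] Yu. D. Burago and V. A. Zalgaller, Polyhedral embedding of a net, *Vestnik Leningrad. Univ.* 15 (1960), 66–80.

[6] P. G. Ciarlet and P.-A. Raviart, Maximum principle and uniform convergence for the finite element method, *Comput. Methods Appl. Mech. Engrg.* 2 (1973), 17–31.

[7] R. Kimmel and J. A. Sethian, Computing geodesic paths on manifolds, *Proc. Natl. Acad. Sci. USA* 95 (1998), 8431–8435.

[8] H. Maehara, On a proper acute triangulation of a polyhedral surface, *Discrete Math.* 311 (2011), 1903–1909.

[9] S. Saraf, Acute and nonobtuse triangulations of polyhedral surfaces, *European J. Combin.* 30 (2009), 833–840.
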